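\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sb}{\mathbb S}
\newcommand{\Bb}{\mathbb B}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\Isol}{\mathsf{Isol}}
\newcommand{\Att}{\mathsf{Att}}
\newcommand{\Wu}{W^{\mathrm u}}
\DeclareMathOperator{\Inv}{Inv}
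\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}

\title{Continuation spaces in dynamics:\\ the Conley index and algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The isolated invariant sets of smooth vector fields on $\R^n$ form an \'etal\'e space whose paths are continuations. We determine the weak homotopy type of this space when contracting directions may be added to the phase space. It is the space of pointed compact codimension zero submanifolds of Euclidean space, and the Conley index is the map that records their homotopy type. The homotopy fiber of the Conley index over a finite complex $Y$ is the loop space of Waldhausen's smooth Whitehead space of $Y$. This answers, stably and for any number of parameters, Conley's question of how far the index determines continuation. The result extends to totally ordered Morse decompositions. It yields obstructions that force bifurcations and are invisible to the Conley index, already in two-parameter families through an attracting periodic orbit.
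\end{abstract}

\section{Introduction}

To understand a parametrized dynamical system one follows its invariant sets as the parameters move, and one locates the parameter values at which they can no longer be followed. Conley's theory does this without any assumption of hyperbolicity. An isolating neighborhood survives small perturbations of the equations, so the set it isolates has a well-defined successor in each nearby system, however much its internal structure changes.

Conley \cite{Conley} and Montgomery \cite{Mont} assembled these successors into an \'etal\'e space over the space of systems,
\[
\Pi[\Isol]=\bigl\{(v,S)~\big|~S\text{ is an isolated invariant set of }v\bigr\}.
\]
A path in this space is a continuation, and the Conley index is constant along paths, cf.\ \cite{Salamon}. In \cite[p.~83]{Conley} Conley asked about the opposite direction:
\begin{center}
\emph{How much of the continuation class of an isolated invariant set does its index determine?}
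\end{center}

Franzosa \cite{Franzosa} extended continuation to Morse decompositions. Dowling, Kalies and Vandervorst \cite{DKV} placed these constructions in a common framework. They built \'etal\'e spaces of attractors and Morse representations, pulled them back to a parameter space $\Lambda$, and proposed the resulting sheaves as a means of classifying bifurcations. A section of such a sheaf is a map from $\Lambda$ to the \'etal\'e space. The invariants of a section that survive all deformations of the system are therefore the homotopy invariants of this map. So the search for complete invariants of sections, and Conley's question with parameters, lead to the same problem: find the homotopy type of $\Pi[\Isol]$ and the homotopy fiber of the Conley index.

Several parts of this picture are known. Reineck showed that isolated invariant sets continue to gradient flows \cite{Reineck1} and, under hypotheses of simple connectivity, to gradient flows with the least number of critical points allowed by the index \cite{Reineck2}. Bartsch \cite{Bartsch} and Mrozek, Reineck and Srzednicki \cite{MRS} refined the index to an index over a base space. Jongeneel \cite{Jongeneel} studied Conley's question for asymptotically stable equilibria. The closest earlier result is due to Kvalheim \cite{Kvalheim}: for $n\ne4,5$ the space of vector fields on $\R^n$ with a globally asymptotically stable equilibrium is weakly equivalent to the space of $n$-discs in $\R^n$. We know of no earlier description of the higher homotopy of $\Pi[\Isol]$.

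We solve the problem for arbitrary isolated invariant sets of smooth vector fields on Euclidean space, in the stable sense that equations $\dot y=-y$ may be appended. This operation changes neither the invariant set, nor the dynamics on it, nor its index. Write $\Pi_\infty$ for the resulting limit of the spaces $\Pi[\Isol]$, and $\cI$ for the classifying space of pointed fibrations whose fibers have the homotopy type of finite complexes. The argument follows the diagram
\begin{equation}\label{outline}
\Pi_\infty\ \xleftarrow{\ \simeq\ }\ \{\text{attractors containing a base sink}\}\ \simeq\ \{\text{pointed attracting blocks}\}\ \longrightarrow\ \cI .
\end{equation}

Section \ref{sec:spaces} sets up the spaces. Section \ref{sec:att} identifies the \'etal\'e space of attractors on any manifold with the space of compact codimension zero submanifolds. Section \ref{sec:drain} contains the main dynamical step. We use one extra contracting direction to drain every orbit that leaves a family of isolated invariant sets into a fixed sink, without changing the flow near the family. This gives the first arrow in \eqref{outline} and classifies families by bundles of manifolds (Theorem \ref{thm:class}). Section \ref{sec:index} realizes the Conley index as a map $h\colon\Pi_\infty\to\cI$, and Section \ref{sec:fiber} computes its fiber.

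\medskip
\noindent\textbf{Theorem} (Fiber Theorem, cf.\ Thm.\ \ref{thm:fiber})
\emph{For every finite pointed complex $Y$, the homotopy fiber of the Conley index $h\colon\Pi_\infty\to\cI$ over $Y$ is weakly equivalent to $\Omega\Wh(Y)$.}
\medskip

\noindent Here $\Wh(Y)$ is the smooth Whitehead space, the factor that splits off stable homotopy from Waldhausen's algebraic $K$-theory of $Y$:
\[
A(Y)\simeq\Omega^\infty\Sigma^\infty(Y_+)\times\Wh(Y).
\]
Thus the continuation data that the index forgets are measured exactly by algebraic $K$-theory. Section \ref{sec:morse} shows that Morse decompositions introduce no obstruction of a new kind.

\medskip
\noindent\textbf{Theorem} (cf.\ Thm.\ \ref{thm:morse})
\emph{For totally ordered Morse decompositions with $r$ Morse sets, the homotopy fiber of the filtered Conley index over $Y_1\subset\dots\subset Y_r$ is weakly equivalent to $\prod_i\Omega\Wh(Y_i)$.}
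\medskip

In Sections \ref{sec:bif} and \ref{sec:examples} these results are applied to bifurcations. A family over a sphere that is essential in $\Pi_\infty$ forces a bifurcation in every system over the disc that extends it. Such families exist in abundance even when their index is the trivial fibration.

\medskip
\noindent\textbf{Theorem} (cf.\ Thms.\ \ref{thm:trivial}, \ref{thm:periodic} and \ref{thm:every})
\emph{The isolated invariant sets of trivial index form a component of $\Pi_\infty$ with $\pi_1=0$, $\pi_2\cong\Z/2$, $\pi_3=0$ and $\pi_4\cong\Z$. Through an attracting periodic orbit there are infinitely many inequivalent loops along which the index is a trivial fibration. Through every isolated invariant set there are infinitely many inequivalent $4$-spheres with this property.}
\medskip

The link to $K$-theory is the stable parametrized $h$-cobordism theorem of Waldhausen, Jahren and Rognes \cite{WJR}, which we quote. The differential topology in Section \ref{sec:fiber} adapts their comparison of thickenings with $h$-cobordisms, cf.\ \cite{Wal82} and \cite[Ch.~4]{WJR}. Section \ref{sec:att} extends the sublevel set idea of \cite{Kvalheim} to all attractors. The drain is a dynamical form of coning off the exit set, and it resembles the doubling argument for generating functions in \cite{ACGK}.

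Our obstructions are valid in every dimension, but their completeness is proved only after stabilization. We do not treat maps, or continuous flows that are not generated by smooth vector fields.

\section{Spaces of isolated invariant sets}\label{sec:spaces}

Let $X$ be a smooth manifold without boundary. We give the space $\fX(X)$ of smooth vector fields the topology of uniform convergence of all derivatives on compact sets. The fields need not be complete. For compact $N\subset X$, let $\Inv_v(N)$ be the union of the orbits of $v$ that exist for all time and stay in $N$. If $\Inv_v(N)\subset\Int N$, then $N$ is an \emph{isolating neighborhood} and $\Inv_v(N)$ is an \emph{isolated invariant set}.

The set of pairs $(v,x)$ with $x\in\Inv_v(N)$ is closed, so $\Inv_v(N)$ is upper semicontinuous in $v$. Hence an isolating neighborhood remains isolating for nearby fields, and two isolating neighborhoods of the same set still isolate a common set for nearby fields. The sets
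\[
\bigl\{(v,\Inv_v(N))~\big|~v\in O\bigr\},\qquad O\subset\fX(X)\text{ open, $N$ isolating for all }v\in O,
\]
are therefore a basis for a topology on $\Pi[\Isol]$, and the projection to $\fX(X)$ is a local homeomorphism, cf.\ \cite{Mont} and \cite[Sects.~4--5]{DKV}. For $X=\R^n$, $n\ge1$, we denote this \'etal\'e space by $\Pi_n$.

\begin{definition}
A \emph{family} of isolated invariant sets over a compact metrizable space $\Lambda$ is a continuous map $\lambda\mapsto(v_\lambda,S_\lambda)$ from $\Lambda$ to $\Pi[\Isol]$. Two families are \emph{related by continuation} if they are homotopic.
\end{definition}

A continuous map $v\colon\Lambda\to\fX(X)$ defines a \emph{total flow} on $\Lambda\times X$, in which $\lambda$ is constant. We identify a subset $S\subset\Lambda\times X$ with the collection of its slices $S_\lambda$.

\begin{lemma}\label{lem:total}
Let $v\colon\Lambda\to\fX(X)$ be continuous. Then $(v,S)$ is a family if and only if $S$ is an isolated invariant set of the total flow.
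\end{lemma}
\begin{proof}
See Appendix \ref{app:proofs}.
\end{proof}

\begin{definition}
\emph{Stabilization} is the continuous injection
\[
\sigma\colon\Pi_n\to\Pi_{n+1},\qquad \sigma(v,S)=(\sigma v,\,S\times\{0\}),\qquad \sigma v(x,y)=(v(x),-y).
\]
Two families are \emph{stably related by continuation} if they become homotopic after finitely many stabilizations.
\end{definition}

All homotopy-theoretic statements refer to singular complexes. Given spaces $E_n$ and injections $\sigma\colon E_n\to E_{n+1}$, we write $E_\infty$ for the union of their singular complexes. For a finite polyhedron $\Lambda$, the set $[\Lambda,\Pi_\infty]$ is then the set of stable continuation classes of families over $\Lambda$. We will use the following standard criterion.

\begin{itemize}
\item[(C)] Let $E'_n\subset E_n$ be subspaces preserved by $\sigma$. Suppose that every map $(D^k,\Sb^{k-1})\to(E_n,E'_n)$, $k\ge0$, can be deformed into the subspace through maps of pairs, after finitely many stabilizations. Then $E'_\infty\to E_\infty$ is a weak equivalence.
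\end{itemize}

\begin{remark}
The space $\Pi_n$ is locally path connected because $\fX(\R^n)$ is. Its quasicomponents are thus its path components, and for $\Lambda$ a point our notion of continuation is that of \cite{Mont,DKV}.
\end{remark}

\section{Continuation of attractors}\label{sec:att}

An \emph{attractor} of $v$ is an asymptotically stable compact invariant set $A$. Its open basin is denoted by $U=U(v,A)$. A \emph{block} for $v$ is a compact smooth codimension zero submanifold $W\subset X$ along whose boundary $v$ points strictly inward. Then $A=\Inv_v(W)$ is an attractor, and we call $W$ a block for $A$. The flow deformation retracts $U$ onto $W$.

Every attractor has a smooth proper Lyapunov function $U\to[0,\infty)$ that vanishes exactly on $A$ and has negative derivative along $v$ on $U\smallsetminus A$, cf.\ \cite{Wilson,FP}. Its sublevel sets are blocks, so each compact subset of $U$ lies in the interior of a block for $A$. Blocks persist under perturbation. The attractors therefore form an open subspace $\Pi[\Att]\subset\Pi[\Isol]$, which is the \'etal\'e space of attractors of \cite{DKV}. A family of attractors is asymptotically stable for the total flow, and its \emph{total basin} has slices $U(v_\lambda,A_\lambda)$.

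Let $\cW(X)$ be the space of compact codimension zero submanifolds of $X$, with the $C^\infty$ topology. For compact $K\subset X$ put
\begin{align*}
\cA(X;K)&=\{(v,A)\in\Pi[\Att]~|~K\subset U(v,A)\},\\
\cW(X;K)&=\{W\in\cW(X)~|~K\subset\Int W\},\\
\cB(X;K)&=\{(v,W)\in\fX(X)\times\cW(X;K)~|~W\text{ is a block for }v\}.
\end{align*}
The map $(v,W)\mapsto(v,\Inv_v(W))$ is continuous by Lemma \ref{lem:total}.

\begin{lemma}\label{lem:blocks}
Let $(\Lambda,\Lambda_0)$ be a pair of finite polyhedra.
\begin{enumerate}
\item[(i)] Let $(v,A)$ be a family of attractors over $\Lambda$, and let $K$ be a compact subset of its total basin. A continuous choice of blocks $W_\lambda$ for $A_\lambda$ with $K_\lambda\subset\Int W_\lambda$, given over $\Lambda_0$, extends over $\Lambda$.
\item[(ii)] Let $W\colon\Lambda\to\cW(X)$ be continuous. A continuous choice of fields $v_\lambda$ for which $W_\lambda$ is a block, given over $\Lambda_0$, extends over $\Lambda$.
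\end{enumerate}
\end{lemma}

\begin{proof}
In both parts the required conditions are open and can be met at each single parameter. Composing with a neighborhood retraction extends the given solution to a neighborhood of $\Lambda_0$, and near any other parameter there is a constant solution. It remains to patch these solutions with a partition of unity $t_i(\lambda)$. In (ii) we take the convex combination of the fields.

For (i) we define convex combinations of blocks $W_i$ for one attractor $A$. Each orbit in $U\smallsetminus A$ crosses $\partial W_i$ exactly once, and does so transversally. Let $\tau_i(x)$ be the signed time from $x$ to this crossing. Then $\tau_i$ is smooth on $U\smallsetminus A$, its derivative along $v$ is $-1$, and $W_i=A\cup\{\tau_i\le0\}$. The function $\tau=\sum t_i\tau_i$ also has derivative $-1$ along $v$. It vanishes once on each orbit, at a time between the crossing times of the $\partial W_i$. Hence $W=A\cup\{\tau\le0\}$ is a block for $A$ with
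\[
\textstyle\bigcap W_i\subset W\subset\bigcup W_i .
\]
It depends continuously on the data by the implicit function theorem, and it equals $W_i$ where $t_i=1$.
\end{proof}

\begin{theorem}\label{thm:att}
For every manifold $X$ and compact $K\subset X$, the maps
\[
\cA(X;K)\longleftarrow\cB(X;K)\longrightarrow\cW(X;K)
\]
are weak equivalences. In particular $\Pi[\Att]\simeq\cW(X)$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:blocks} both maps have the lifting property for all pairs $(D^k,\Sb^{k-1})$.
\end{proof}

\begin{remark}\label{rem:round}
Suppose that $Z$ has corners, near which it is given by $\max(g_1,g_2)\le0$ or by $\min(g_1,g_2)\le0$, and that $v$ points strictly inward along each closed face. Round the corners by replacing $\max$ and $\min$ with smooth approximations whose partial derivatives are nonnegative and sum to $1$. The result is a block for $\Inv_v(Z)$. This can be done continuously in families, and uniquely up to isotopy. For example, let $J=[-1,1]$. If $W$ is a block for $(v,A)$, then $W\times J$ with rounded corners is a block for $\sigma(v,A)$.
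\end{remark}

\section{Draining isolated invariant sets}\label{sec:drain}

Let $\Bb$ be the closed unit ball in $\R^n$. We call $v$ \emph{anchored} if $\langle v(x),x\rangle<0$ for $0<|x|\le1$. This condition is convex and is preserved by $\sigma$. It makes $\{0\}$ an attractor with block $\Bb$, whose basin we denote by $U_0$. The unstable set $\Wu(S)$ consists of the points whose orbits approach $S$ as $t\to-\infty$.

\begin{definition}
A pair $(v,S)\in\Pi_n$ is \emph{drained} if $v$ is anchored, $0\notin S$, and $\Wu(S)\smallsetminus S\subset U_0$. The drained pairs form a subspace $\Pi_n^\bullet\subset\Pi_n$. Let $\cA_n^\bullet$ be the space of attractors $(v,A)$ with $v$ anchored and $0\in A$.
\end{definition}

\begin{lemma}\label{lem:form}
The assignments $S=A\smallsetminus U_0$ and $A=\Wu(S)\cup\{0\}$ are mutually inverse bijections between families in $\cA_n^\bullet$ and families in $\Pi_n^\bullet$. They commute with $\sigma$.
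\end{lemma}
\begin{proof}
See Appendix \ref{app:proofs}.
\end{proof}

In the terminology of \cite{DKV}, the set $A\smallsetminus U_0$ is the Conley form of the attractors $A$ and $\{0\}$. The next theorem shows that every family has this form after one stabilization, and that the construction can be made relative to parameters where it already has this form.

\begin{theorem}[Drainage Theorem]\label{thm:drain}
Let $(v,S)\colon\Lambda\to\Pi_n$ be a family that is drained over a closed, possibly empty, set $\Lambda_0\subset\Lambda$. Then $\sigma(v,S)$ is homotopic to a drained family, through families that are drained over $\Lambda_0$. During the homotopy the invariant set, together with the vector field near it, changes only by a translation in the new coordinate.
\end{theorem}

\begin{proof}
\emph{Step 1: choices.} Let $N\subset\Lambda\times\R^n$ be an isolating neighborhood of $S$ that is disjoint from $\Lambda_0\times\Bb$. Let $A\subset\Lambda_0\times\R^n$ be the compact attractor of Lemma \ref{lem:form}. Choose a ball whose interior contains $\Bb$ and all slices of $N$ and $A$. Outside this ball, deform $v_\lambda$ linearly to a field that equals $-x$ far away. This affects neither $S$ nor $A$. We may therefore assume that $v_\lambda(x)=-x$ for large $|x|$, and then all fields below are complete.

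Choose a compact neighborhood $N_1\subset\Int N$ of $S$. Choose a continuous family of smooth functions $\theta(\lambda,\cdot)\colon\R^n\to[0,1]$ with $\theta=1$ on $N_1$ and $\supp\theta\subset\Int N$. By compactness there are $\delta>0$ and $t_0>0$ with the following properties.
\begin{enumerate}
\item[(a)] An orbit of $v$ needs time greater than $\delta$ to go from $\supp\theta$ to the complement of $\Int N$.
\item[(b)] An orbit of $v$ that starts in $A\smallsetminus\Int N_1$ lies in $\Lambda_0\times\Bb$ at time $t_0$.
\end{enumerate}
For (b), note that $A\smallsetminus\Int N_1$ is a compact subset of the total basin of $0$. Fix $T>2\max(e^\delta,e^{t_0})$, and smooth functions $\beta,\kappa\colon\R\to[0,1]$ with
\[
\beta=1\text{ on }(-\infty,1],\quad\beta=0\text{ on }[2,\infty),\qquad
\kappa=0\text{ on }(-\infty,Te^{-\delta}],\quad\kappa=1\text{ near }T.
\]

\emph{Step 2: the homotopy.} Consider the system
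\begin{equation}\label{drain}
\begin{aligned}
\dot x&=\bigl(1-s\beta(y)\bigr)\,v_\lambda(x)-s\beta(y)\,x,\\
\dot y&=-y+aT\,\theta(\lambda,x)\,\bigl(1-s+s\kappa(y)\bigr),
\end{aligned}
\end{equation}
where $(a,s)$ moves along the two segments $(0,0)\to(1,0)\to(1,1)$. At $(0,0)$ this is $\sigma v$. There is $\varepsilon>0$ such that, along the whole path, \eqref{drain} reads
\begin{equation}\label{product}
\dot x=v_\lambda(x),\qquad\dot y=-(y-aT)\qquad\text{on }N_1\times[aT-\varepsilon,aT+\varepsilon].
\end{equation}
By Lemma \ref{lem:total}, the sets $S^a=S\times\{aT\}$ form a homotopy of families. This also proves the last assertion of the theorem.

Let $(x(t),y(t))$ be an orbit of \eqref{drain} in $\Wu(S^a)\smallsetminus S^a$. For very negative $t$ it lies in the region \eqref{product}. There $y(t)=aT$, since $y$ is bounded in the past, and $x(t)$ coincides with an orbit $\gamma(t)$ of $v_\lambda$ in $\Wu(S)$. The curve $(\gamma(t),aT)$ solves \eqref{drain} as long as $\gamma$ stays in $N_1$. Hence $\gamma$ is not contained in $S$, and so it leaves $N$ at some time. We must show that $(x(t),y(t))\to0$ if $\lambda\in\Lambda_0$ or if $(a,s)=(1,1)$.

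\emph{Step 3: $\lambda\in\Lambda_0$.} On $\Bb\times\R$ we have $\theta=0$. There $\dot y=-y$, and $\dot x$ is a convex combination of the anchored fields $v_\lambda(x)$ and $-x$. So \eqref{drain} is anchored, $0\notin S^a$, and every orbit that meets $\Bb\times\R$ converges to $0$. It suffices to show that $x(t)$ reaches $\Bb$.

If $s=0$, then $x(t)=\gamma(t)$ for all $t$, and $\gamma$ converges to $0$ because $S_\lambda$ is drained. If $s>0$, then $a=1$. Let $t_1$ be the first time at which $\gamma$ leaves $\Int N_1$. Then $x(t_1)=\gamma(t_1)$ lies in $A\smallsetminus\Int N_1$, and $y(t_1)=T$. Since $\dot y\ge-y$, we have $y\ge Te^{-t_0}>2$ on $[t_1,t_1+t_0]$. Thus $\beta(y)=0$ and $x=\gamma$ on this interval, and $x(t_1+t_0)\in\Bb$ by (b).

\emph{Step 4: $(a,s)=(1,1)$ and $\lambda$ arbitrary.} For $y\le Te^{-\delta}$ we have $\dot y=-y$, and for $y\le1$ also $\dot x=-x$. So \eqref{drain} is anchored, $0\notin S^1$, and every orbit that meets $\{y\le Te^{-\delta}\}$ converges to $0$.

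Suppose that our orbit has $y>Te^{-\delta}$ at all times. Then $\beta(y)=0$ and $x=\gamma$ at all times. Moreover $y\le T$, because $\dot y\le T-y$ and $y=T$ in the past. Let $t_2$ be the first time at which $\gamma$ leaves $\Int N$. By (a), $\theta$ vanishes along $\gamma$ on $[t_2-\delta,t_2]$. Hence $\dot y=-y$ on this interval and $y(t_2)\le Te^{-\delta}$, a contradiction.
\end{proof}

Write $\cA^0_n=\cA(\R^n;\{0\})$. This is the space of attractors whose basin contains the origin.

\begin{theorem}\label{thm:class}
The Conley form and the inclusion are weak equivalences
\[
\Pi_\infty\longleftarrow\cA^\bullet_\infty\longrightarrow\cA^0_\infty .
\]
Consequently $\Pi_\infty$ is weakly equivalent to the homotopy colimit of the spaces $\cW(\R^n;\{0\})$ along the maps $W\mapsto W\times J$, with corners rounded. For a finite polyhedron $\Lambda$, stable continuation classes of families over $\Lambda$ correspond bijectively to maps $\Lambda\to\cW(\R^n;\{0\})$, taken up to isotopy and products with $J$.
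\end{theorem}

\begin{proof}
The left map is a weak equivalence by Lemma \ref{lem:form}, Theorem \ref{thm:drain} and (C).

If $v$ is anchored, then $0\in A$ is equivalent to $\Bb\subset U(v,A)$. Every $W\in\cW(\R^n;\Bb)$ is a block for some anchored field, and anchoring is a convex condition. So the proof of Theorem \ref{thm:att} applies to anchored fields and gives $\cA_n^\bullet\simeq\cW(\R^n;\Bb)$. Under this equivalence $\cA^\bullet_n\to\cA^0_n$ becomes the inclusion $\cW(\R^n;\Bb)\subset\cW(\R^n;\{0\})$. The inclusion is a weak equivalence, because dilations by factors $c\ge1$ preserve both spaces and move any compact family into the smaller one. The remaining statements follow from Theorem \ref{thm:att} and Remark \ref{rem:round}.
\end{proof}

\section{The Conley index as a map}\label{sec:index}

For a finite pointed complex $Y$, let $\hAut_*(Y)$ be the monoid of its pointed self-homotopy equivalences. Its classifying space classifies pointed fibrations with fiber $Y$, cf.\ \cite{May}. Put
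\[
\cI=\coprod_{Y}B\!\hAut_*(Y),
\]
with one summand for each pointed homotopy type. We represent $Y$ by a compact codimension zero submanifold $M\subset\R^m$ with base point $0\in\Int M$, for instance a regular neighborhood of an embedded polyhedron.

\begin{definition}
A \emph{marking} of $(v,A)\in\cA^0_n$ is a pointed homotopy equivalence $u\colon M\to U(v,A)$. The marked attractors $(v,A,u)$ form a subspace $\cF_n=\cF_n(M)$ of $\cA_n^0\times C(M,\R^n)$.
\end{definition}

Stabilization replaces $U$ by $U\times\R$, so it acts on marked attractors. It commutes with the action of $G=\hAut_*(M)$ by precomposition.

\begin{lemma}\label{lem:fib}
The projection $\cF_n\to\cA_n^0$ is a Serre fibration. The action of $G$ on any point gives a weak equivalence from $G$ to the fiber through that point.
\end{lemma}
\begin{proof}
Consider a family over $[0,1]^k\times[0,1]$ that is marked over $[0,1]^k\times\{0\}$. By Lemma \ref{lem:blocks} there are blocks $W_{\lambda,t}$ whose interiors contain $0$ and, for $t=0$, the images of the markings. Isotopy extension gives a continuous family of pointed diffeomorphisms $W_{\lambda,0}\to W_{\lambda,t}$ that starts at the identity. Composing the markings with these solves the lifting problem, since blocks are deformation retracts of basins. The second statement holds because a marking is a pointed homotopy equivalence.
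\end{proof}

Let $\cA^0_\infty(Y)$ be the union of the components of $\cA^0_\infty$ that admit a marking by $M$. By Lemma \ref{lem:fib}, the homotopy orbit space $\cF_\infty/\!\!/G$ maps to $\cA^0_\infty(Y)$ by a weak equivalence. It also maps to $BG$, with homotopy fiber $\cF_\infty$, cf.\ \cite{May}. Every basin has the homotopy type of a finite complex. Together with Theorem \ref{thm:class}, these maps therefore define a homotopy class
\[
h\colon\Pi_\infty\to\cI .
\]
It classifies the pointed bundle of blocks, and \emph{its homotopy fiber over $Y$ is $\cF_\infty(M)$}.

The map $h$ is the Conley index. To state this precisely, let $(N,L)$ be an index pair for the total set of a family over $\Lambda$. The \emph{index over $\Lambda$} is the fiberwise pointed homotopy type of $N\cup_L\Lambda$, whose fibers are $N_\lambda/L_\lambda$, cf.\ \cite{Bartsch}. It does not depend on the index pair, because the flow-defined equivalences between index pairs \cite{Salamon} preserve $\lambda$.

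\begin{proposition}
For a family $\xi\colon\Lambda\to\Pi_n$ over a finite polyhedron, $h\circ\xi$ classifies the index of $\xi$ over $\Lambda$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{thm:drain} with $\Lambda_0=\emptyset$, and take an index pair $(N,L)$ for $\xi$ inside the set $N_1$ of its proof. By \eqref{product}, the product of $(N,L)$ with $[T-\varepsilon,T+\varepsilon]$ is an index pair for the drained family. If $W$ is a family of blocks for the associated attractors with $\Bb\subset\Int W_\lambda$, then $(W,\Lambda\times\Bb)$ is another. Collapsing $\Bb$ to $0$ in each fiber of $W$ is a fiberwise pointed homotopy equivalence.
\end{proof}

\section{The fiber of the Conley index}\label{sec:fiber}

\subsection{Spaces of $h$-cobordisms}

For a compact smooth manifold $P$, let $H(P)$ be the space of smooth $h$-cobordisms on $P$ that are trivial over $\partial P$. We use the model of \cite{Wal82}, in which they are codimension zero submanifolds $V\subset P\times[0,3)$ containing a neighborhood of $P\times\{0\}$. Let $P$ be closed. Stretching a collar shows that we may restrict to those $V$ that contain $P\times[0,1]$ in their interior. For these the stabilization $\Sigma\colon H(P)\to H(P\times J)$ is given by
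\begin{equation}\label{Sigma}
\Sigma V=\bigl(P\times J\times[0,1]\bigr)\cup\bigl(V\times\tfrac12J\bigr),\qquad\text{with corners rounded.}
\end{equation}
The stable $h$-cobordism space $\cH(P)$ is the homotopy colimit of the spaces $H(P\times J^l)$ under stabilization. We quote three results.

\begin{enumerate}
\item[(H1)] The map $H(P)\to\cH(P)$ is $k$-connected if $\dim P\ge\max(2k+7,3k+4)$, cf.\ \cite{Igusa88} and \cite[Sect.~6]{Rognes03}.
\item[(H2)] $\cH$ extends to a homotopy functor on finite complexes. The map induced by $P\subset P\times J$ comes from $\Sigma$, and a codimension zero embedding acts by extending cobordisms trivially, cf.\ \cite{Wal82} and \cite[Thms.~1.1, 1.2]{GIMM}. For $k\ge2$, a $(k+1)$-connected map induces a $k$-connected map, cf.\ \cite{Wal78} and \cite[Thm.~2.17]{CP}.
\item[(H3)] There is a homotopy equivalence $\cH(P)\simeq\Omega\Wh(P)$, cf.\ \cite[Thm.~0.1]{WJR}.
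\end{enumerate}

The $h$-cobordisms may be placed in any ambient manifold. If $P$ is closed and $Z$ is a manifold with boundary $P$, let $H(P;Z)$ be the space of compact codimension zero submanifolds $V\subset Z$ that contain a neighborhood of $P$ and are $h$-cobordisms on $P$.

\begin{lemma}\label{lem:ambient}
Let $\dim P\ge5$, and let $Z'\subset Z$ be an open set containing $P$. Then $H(P;Z')\to H(P;Z)$ is a weak equivalence.
\end{lemma}
\begin{proof}
See Appendix \ref{app:proofs}.
\end{proof}

\subsection{Straightening the markings}

For $n\ge m$, let $\cG_n=\cG_n(M)\subset\cF_n$ consist of the marked attractors whose marking is the inclusion $i\colon M\subset\R^m\subset\R^n$. It is a union of path components of $\cA(\R^n;M)$.

\begin{lemma}\label{lem:straight}
The inclusion $\cG_\infty\to\cF_\infty$ is a weak equivalence.
\end{lemma}
\begin{proof}
We check (C). Let $(v_\lambda,A_\lambda,u_\lambda)$, $\lambda\in D^k$, be a family in $\cF_n$ with $u_\lambda=i$ on $\partial D^k$. The total basin is open, so after a homotopy relative to $\partial D^k$ we may assume that $u$ is smooth on $D^k\times M$. Define
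\[
e_{\lambda,t}\colon M\to\R^n\times\R^m,\qquad e_{\lambda,t}(x)=\bigl((1-t)x+t\,u_\lambda(x),\ t(1-|\lambda|^2)\,x\bigr),\qquad 0\le t\le1 .
\]
If $t=0$ or $|\lambda|=1$, then $e_{\lambda,t}=i$. Otherwise its second component is an embedding. So $e$ is a smooth family of pointed embeddings. Isotopy extension with parameters gives diffeomorphisms $g_{\lambda,t}$ of $\R^{n+m}$ with $g_{\lambda,t}\circ i=e_{\lambda,t}$, equal to the identity if $t=0$ or $|\lambda|=1$.

Stabilize $m$ times, so that the basins become $U_\lambda\times\R^m$. First move the marking $(u_\lambda,0)$ linearly to $e_{\lambda,1}$. Then pull back the field, the attractor and the marking by $g_{\lambda,t}$, as $t$ goes from $0$ to $1$. By Lemma \ref{lem:total} this is a homotopy of families. It is constant over $\partial D^k$, and it ends with the marking $g_{\lambda,1}^{-1}\circ e_{\lambda,1}=i$.
\end{proof}

\subsection{Blocks as $h$-cobordisms}

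Choose a proper smooth function $f_m$ on $\R^m$ that is bounded below, has no critical value in $[0,3]$, and satisfies $M=\{f_m\le0\}$. Choose a proper smooth even function $q$ with $q=0$ on $J$ and $q'>0$ on $(1,\infty)$. Define inductively
\[
f_{n+1}(x,y)=f_n(x)+q(y),\qquad M_n=\{f_n\le0\},\qquad P_n=\partial M_n,\qquad Z_n=\R^n\smallsetminus\Int M_n .
\]
No $f_n$ has a critical value in $[0,3]$. The normalized gradient flow identifies $f_n^{-1}[0,3)$ with $P_n\times[0,3)$. There are codimension zero inclusions $j\colon P_n\times J\subset P_{n+1}$, and they respect these collars.

Write points of $\R^n$ as $(x,y)\in\R^m\times\R^{n-m}$. Both $M_n$ and the rounding of $M\times D^{n-m}$ are blocks for the same attractor of the field $(-\nabla f_m(x),-y)$. They are therefore isotopic. In particular $M_n$ has a handle decomposition with handles of index at most $m$, so
\begin{equation}\label{cells}
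M_n\text{ is obtained from }P_n\text{ by attaching cells of dimension at least }n-m.
\end{equation}

The dilations $(x,y)\mapsto(x,cy)$, $c\ge1$, preserve $\cW(\R^n;M_n)$ and $\cW(\R^n;M)$, and they move any compact family in the second space into the first. With Theorem \ref{thm:att} this gives
\begin{equation}\label{dilate}
\cW(\R^n;M_n)\simeq\cW(\R^n;M)\simeq\cA(\R^n;M).
\end{equation}
Via $V\mapsto M_n\cup V$, the space $H(P_n;Z_n)$ is a union of path components of $\cW(\R^n;M_n)$. Let $\cG'_n\subset\cG_n$ be the corresponding union of components under \eqref{dilate}. For $n\ge6$, Lemma \ref{lem:ambient} yields a weak equivalence
\[
\gamma_n\colon H(P_n)\simeq H(P_n;Z_n)\simeq\cG'_n .
\]

\begin{lemma}\label{lem:cofinal}
We have $\sigma^3(\cG_n)\subset\cG'_{n+3}$.
\end{lemma}
\begin{proof}
A point of $\sigma^3(\cG_n)$ has a block that is the rounded product of an $n$-manifold with $D^3$. After a dilation we obtain $W\in\cW(\R^{n+3};M_{n+3})$ such that $M_{n+3}\to W$ is a homotopy equivalence and $(W,\partial W)$ is $2$-connected. Put $V=W\smallsetminus\Int M_{n+3}$.

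By \eqref{cells}, the pairs $(M_{n+3},P_{n+3})$ and $(W,V)$ are $2$-connected. So the inclusions of $P_{n+3}$, $\partial W$ and $V$ in $W$ all induce isomorphisms on $\pi_0$ and $\pi_1$. Excision in the universal covers gives
\[
H_*(\widetilde V,\widetilde P_{n+3})\cong H_*(\widetilde W,\widetilde M_{n+3})=0 .
\]
Hence $P_{n+3}\to V$ is a homotopy equivalence. By Poincar\'e--Lefschetz duality with local coefficients, so is $\partial W\to V$. Thus $V$ is an $h$-cobordism.
\end{proof}

\begin{lemma}\label{lem:ladder}
For $n\ge\max(m,6)$ we have $\sigma(\cG'_n)\subset\cG'_{n+1}$, and the following square commutes up to homotopy:
\[
\begin{tikzcd}
H(P_n)\arrow[r,"j_*\Sigma"]\arrow[d,"\gamma_n"']&H(P_{n+1})\arrow[d,"\gamma_{n+1}"]\\
\cG'_n\arrow[r,"\sigma"]&\cG'_{n+1}.
\end{tikzcd}
\]
\end{lemma}
\begin{proof}
Consider the pairs $(v,V)$ such that $V\in H(P_n)$ contains $P_n\times[0,1]$ in its interior, $W=M_n\cup V$ is a block for $v$, and $v=-\nabla f_n$ on $\{f_n\le1\}$. The conditions on $v$ are convex. As in Lemma \ref{lem:blocks}(ii), the space of these pairs is therefore weakly equivalent to $H(P_n)$. On it $\gamma_n$ is represented by $(v,V)\mapsto(v,A)$, where $A=\Inv_v(W)$. Put
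\[
Z=\{f_{n+1}\le1\}\cup\bigl(W\times\tfrac12J\bigr).
\]
By \eqref{Sigma}, the rounding of $Z$ is $M_{n+1}\cup j_*\Sigma V$.

The field $\sigma v$ points strictly inward along the faces of $W\times\frac12J$. On $\{f_{n+1}=1\}$ we have $f_n\le1$, so the derivative of $f_{n+1}$ along $\sigma v$ is
\[
-|\nabla f_n(x)|^2-y\,q'(y).
\]
This is negative: if $|y|>1$ the second term is negative, and if $|y|\le1$ then $f_n(x)=1$ is a regular value. By Remark \ref{rem:round} the rounding of $Z$ is a block for $\sigma v$.

Bounded orbits of $\sigma v$ have $y=0$, and $Z\cap\{y=0\}=W\times\{0\}$. So the attractor of this block is $A\times\{0\}$. We have constructed a map to $\cB(\R^{n+1};M)$ whose two projections are $\sigma(v,A)$ and $M_{n+1}\cup j_*\Sigma V$. This proves both claims.
\end{proof}

\begin{theorem}[Fiber Theorem]\label{thm:fiber}
For every finite pointed complex $Y$, the homotopy fiber of $h\colon\Pi_\infty\to\cI$ over $Y$ is weakly equivalent to $\cH(Y)\simeq\Omega\Wh(Y)$.
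\end{theorem}

\begin{proof}
By Section \ref{sec:index} the fiber is $\cF_\infty$. Lemmas \ref{lem:straight}, \ref{lem:cofinal} and \ref{lem:ladder} give
\[
\cF_\infty\simeq\cG_\infty=\cG'_\infty\simeq\operatorname{hocolim}_n H(P_n),
\]
where the homotopy colimit is taken along $j_*\Sigma$. The projections $P_n\to M$ are compatible with the inclusions $P_n\subset P_{n+1}$. By (H2), the maps
\[
H(P_n)\to\cH(P_n)\to\cH(M)
\]
are therefore compatible with $j_*\Sigma$ up to homotopy, and they define a map from the homotopy colimit to $\cH(M)$. The projection $P_n\to M$ is $(n-m-1)$-connected by \eqref{cells}. By (H1) and (H2), the connectivity of $H(P_n)\to\cH(M)$ tends to infinity with $n$. So the map from the homotopy colimit is a weak equivalence. Now apply (H3).
\end{proof}

\begin{remark}
Sections \ref{sec:index} and \ref{sec:fiber} also apply to unpointed markings, and the space $\cG_n$ does not change. So the map that sends an attractor to the homotopy type $Y$ of its basin has stable homotopy fiber $\Omega\Wh(Y)$ as well.
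\end{remark}

\section{Continuation of Morse decompositions}\label{sec:morse}

An \emph{attractor filtration} of length $r$ for $v$ is a chain $S_1\subset\dots\subset S_r$ of isolated invariant sets in which each $S_i$ is an attractor of the flow restricted to $S_r$. This is the same as a totally ordered Morse decomposition of $S_r$, with empty Morse sets allowed, cf.\ \cite{Conley,Franzosa}. Let $\Pi_n^{(r)}$ be the space of attractor filtrations, topologized as a subspace of $(\Pi_n)^r$.

For a chain $Y_\bullet=(Y_1\subset\dots\subset Y_r)$ of finite pointed complexes, let $\hAut_*(Y_\bullet)$ be the monoid of pointed self-maps of $Y_r$ that restrict to a self-equivalence of each $Y_i$. Put $\cI^{(r)}=\coprod B\!\hAut_*(Y_\bullet)$, with one summand for each homotopy type of chains. This space classifies sequences of fiberwise maps between $r$ pointed fibrations of the kind classified by $\cI$, cf.\ \cite{DK}. The \emph{filtered Conley index} $h^{(r)}$ is constructed in the proof below. It classifies the homotopy type of an index filtration.

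\begin{theorem}\label{thm:morse}
The square
\[
\begin{tikzcd}
\Pi_\infty^{(r)}\arrow[r]\arrow[d,"h^{(r)}"']&(\Pi_\infty)^r\arrow[d,"h\times\dots\times h"]\\
\cI^{(r)}\arrow[r]&\cI^r
\end{tikzcd}
\]
is homotopy cartesian. In particular, the homotopy fiber of $h^{(r)}$ over $Y_\bullet$ is weakly equivalent to $\prod_i\Omega\Wh(Y_i)$.
\end{theorem}

\begin{proof}
\emph{Draining.} Call a filtration drained if $S_r$ is drained. Then every $S_i$ is drained. Indeed, an orbit in $\Wu(S_i)\smallsetminus S_i$ cannot lie in $S_r$, since $S_i$ is an attractor there, so it lies in $\Wu(S_r)\smallsetminus S_r$. By Lemma \ref{lem:form}, drained families of filtrations correspond to families of attractors $0\in A_1\subset\dots\subset A_r$ of anchored fields, with $S_i=A_i\smallsetminus U_0=A_i\cap S_r$. The homotopy of Theorem \ref{thm:drain}, applied to $S_r$, only translates the flow near $S_r$. It therefore carries the whole filtration along. By (C), we may replace $\Pi^{(r)}_\infty$ by the space of these chains of attractors.

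\emph{Blocks.} A \emph{flag} is a sequence $W_1,\dots,W_r$ in $\cW(\R^n)$ with $W_{i-1}\subset\Int W_i$. Apply Lemma \ref{lem:blocks}(i) to $A_1,\dots,A_r$ in turn, including the previous block in the compact set $K$. This solves all extension problems for flags of blocks. Part (ii) holds for flags too, since their boundaries are disjoint. So Theorem \ref{thm:att} holds for chains of attractors and flags. As in Theorem \ref{thm:class}, dilation lets us drop the anchoring and require only that the basin $U_1$ of $A_1$ contain $0$.

\emph{Markings.} Represent $Y_\bullet$ by a flag $M^1,\dots,M^r$ in $\R^m$ with $0\in\Int M^1$. A marking is a pointed map $M^r\to U_r$ that restricts to homotopy equivalences $M^i\to U_i$. The proof of Lemma \ref{lem:fib} applies, with flags in place of blocks. As in Section \ref{sec:index} we obtain $h^{(r)}$, and its homotopy fiber is the space $\cF^{(r)}_\infty$ of marked chains. In the drained case $\Bb\subset W_1\subset\dots\subset W_r$ is an index filtration, and $h^{(r)}$ classifies its homotopy type.

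The map of fibers in the square is the restriction $\cF_\infty^{(r)}\to\prod_i\cF_\infty(M^i)$. In the proof of Lemma \ref{lem:straight}, the embedding $e_{\lambda,1}$ sends $M^i$ into $U_i\times\R^m$, so that proof applies to marked chains without change. It remains to show that $\cG^{(r)}_\infty\to\prod_i\cG_\infty(M^i)$ is a weak equivalence, where $\cG^{(r)}_n$ consists of the chains marked by the inclusion.

\emph{Comparison.} Construct $M^i_n$, $P^i_n$ and $Z^i_n$ from $M^i$ as in Section \ref{sec:fiber}. After multiplying the defining functions successively by large constants, we have $M_n^{i-1}\subset M^i_n$. By Lemmas \ref{lem:cofinal} and \ref{lem:ladder} we may restrict to the part of $\cG_n^{(r)}$ that lies over $\prod_i\cG'_n(M^i)$, with $n$ large. The dilations in \eqref{dilate} identify the map on this part with the inclusion
\[
\bigl\{\text{flags }W_i=M^i_n\cup V_i\bigr\}\ \subset\ \prod_iH(P^i_n;Z^i_n).
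\]
Forgetting $W_1$ is a fiber bundle on the left, by isotopy extension near $\partial W_2$. Its fiber is $H(P_n^1;Z_n^1\cap\Int W_2)$, which maps by a weak equivalence to $H(P_n^1;Z^1_n)$ by Lemma \ref{lem:ambient}. Induction on $r$ shows that the inclusion is a weak equivalence. The last statement follows from Theorem \ref{thm:fiber}.
\end{proof}

\begin{corollary}
Let $\xi_1,\dots,\xi_r$ be families over a finite polyhedron $\Lambda$, and let fiberwise pointed maps $h(\xi_1)\to\dots\to h(\xi_r)$ between their indices be given. Then there is a family of attractor filtrations over $\Lambda$ that realizes these maps and whose $i$th stage is stably related by continuation to $\xi_i$.
\end{corollary}
\begin{proof}
The data define a map from $\Lambda$ to the homotopy pullback of the square.
\end{proof}

\section{Bifurcations and Whitehead spaces}\label{sec:bif}

Following \cite{DKV}, a parameter is a \emph{bifurcation point} of $v\colon\Lambda\to\fX(\R^n)$ if the system is not conjugate to a constant system on any neighborhood of it. Here a conjugacy is a homeomorphism of total phase spaces over the parameters that carries oriented orbits to oriented orbits. The homotopy groups of $\Pi_\infty$ detect bifurcation points from data on the boundary of a parameter region alone.

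\begin{proposition}\label{prop:bif}
Let $\xi=(v,S)$ be a family over $\Sb^k$, $k\ge1$.
\begin{enumerate}
\item[(i)] If $\xi$ is essential in $\Pi_\infty$, then every extension of $v$ to $D^{k+1}$ has a bifurcation point.
\item[(ii)] If $\xi$ is null-homotopic in $\Pi_\infty$, then some stabilization of $\xi$ extends to a family over $D^{k+1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:total}, conjugacies preserve families of isolated invariant sets. In the absence of bifurcation points, the pullback of $\Pi_n$ to $D^{k+1}$ is therefore a covering space, and hence a trivial one. Its section $\xi$ over the connected set $\Sb^k$ then extends over the disc, which proves (i). Part (ii) is the definition of $\Pi_\infty$.
\end{proof}

The Fiber Theorem places these groups in an exact sequence. For a base point of index $Y$ and $k\ge1$ it reads
\begin{equation}\label{les}
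\pi_k\hAut_*(Y)\to\pi_{k+1}\Wh(Y)\to\pi_k\Pi_\infty\xrightarrow{\ h_*\ }\pi_{k-1}\hAut_*(Y)\to\pi_k\Wh(Y).
\end{equation}
The obstruction seen by the Conley index is $h_*[\xi]$. When it vanishes, the remaining obstruction lies in a quotient of $\pi_{k+1}\Wh(Y)$, and there are no others.

For a general connected finite polyhedron $\Lambda$, lifting an equivalence between the indices of two families to a stable continuation is a lifting problem for $h$. Its first obstruction lies in $\pi_0\cH(Y)$, the classical Whitehead group. The later ones lie in the groups $H^k(\Lambda;\pi_{k+1}\Wh(Y))$, $k\ge1$, with local coefficients.

\begin{corollary}
Suppose that every component of $Y$ is simply connected. Families of index $Y$ over a finite graph are classified up to stable continuation by their index over the graph. Every pointed fibration with fiber $Y$ over a finite $2$-complex is the index of a family.
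\end{corollary}
\begin{proof}
The space $\cH(Y)$ is connected by the $h$-cobordism theorem and simply connected by Cerf's theorem \cite{Cerf}. So $h$ is $2$-connected over the component of $Y$.
\end{proof}

\section{Examples of bifurcations invisible to the index}\label{sec:examples}

\subsection{Trivial index}

\begin{theorem}\label{thm:trivial}
The isolated invariant sets of trivial index form a single component of $\Pi_\infty$, which is weakly equivalent to $\Omega\Wh(*)$. Its first homotopy groups are
\[
\begin{array}{c|cccccc}
k&1&2&3&4&5&6\\\hline
\pi_k&0&\Z/2&0&\Z&0&\Z/2
\end{array}
\]
Rationally, $\pi_k$ is $\Q$ if $k$ is a positive multiple of $4$ and is zero otherwise.
\end{theorem}
\begin{proof}
The space $B\!\hAut_*(*)$ is a point, so the first statement follows from Theorem \ref{thm:fiber} and the connectedness of $\cH(*)$. The groups $\pi_{k+1}\Wh(*)$ are computed in \cite{Rognes02,Rognes03,BM}.
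\end{proof}

So there is a family over $\Sb^2$ in which each set can be stably continued to the empty set, although this cannot be done for all parameters at once. Indeed, the families of empty sets form a copy of the contractible space $\fX(\R^n)$. Every family related to this one by continuation therefore has a nonempty member, and every three-parameter system extending it bifurcates.

\subsection{An attracting periodic orbit}

\begin{theorem}\label{thm:periodic}
The fundamental group of $\Pi_\infty$ at an attracting periodic orbit is not finitely generated. There are infinitely many loops through this point, pairwise not stably related by continuation, whose index over $\Sb^1$ is a trivial fibration.
\end{theorem}
\begin{proof}
The index is $Y=\Sb^1\sqcup\{*\}$, and $\hAut_*(Y)\simeq O(2)$. By \cite{HW}, the group $\pi_1\cH(Y)\cong\pi_1\cH(\Sb^1)$ is an infinite direct sum of copies of $\Z/2$. The sequence \eqref{les} becomes
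\[
\Z\longrightarrow\textstyle\bigoplus^\infty\Z/2\longrightarrow\pi_1\Pi_\infty\xrightarrow{\ h_*\ }\Z/2 .
\]
So $\ker h_*$ is an infinite elementary abelian $2$-group of index at most two. It follows that $\pi_1\Pi_\infty$ is not finitely generated. The elements of $\ker h_*$ have at most two conjugates each, so they represent infinitely many free homotopy classes.
\end{proof}

By Proposition \ref{prop:bif}, each essential loop among these forces a bifurcation in every two-parameter system that it bounds.

\subsection{Arbitrary index}

Theorem \ref{thm:class} turns every characteristic class of smooth manifold bundles that is unchanged by products with $J$ into a continuation invariant. One such class is the higher Franz--Reidemeister torsion. For a smooth bundle $W$ over $\Sb^{4l}$, $l\ge1$, with compact oriented fibers, it is a number $\tau(W)\in H^{4l}(\Sb^{4l};\R)=\R$. It vanishes on trivial bundles, is unchanged by products with discs, and is additive under gluing. It defines a nonzero homomorphism $\pi_{4l}\cH(*)\to\R$, as Hatcher's example shows. For these facts see \cite{Igusa02} and \cite[Sects.~4--6]{Igusa08}.

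\begin{theorem}\label{thm:every}
Every component of $\Pi_\infty$ contains, for each $l\ge1$, infinitely many families over $\Sb^{4l}$ that are pairwise not stably related by continuation and whose index is a trivial fibration.
\end{theorem}
\begin{proof}
Let $M$ be a block that represents the component in the sense of Theorem \ref{thm:class}. For large $n$, represent $\alpha\in\pi_{4l}\cH(*)$ by a bundle of $h$-cobordisms on a disc in $P_n$, and extend it trivially to a bundle $V$ of $h$-cobordisms on $P_n$. The blocks $W=M_n\cup V$ define a family in the given component. Its index is a trivial fibration, because $M\to W_\lambda$ is a homotopy equivalence for all $\lambda$. Additivity gives $\tau(W)=\tau(\alpha)$, and $\tau(W)$ is a stable continuation invariant by Theorem \ref{thm:class}. The homomorphism $\tau$ takes infinitely many values.
\end{proof}

\appendix

\section{Table of notation}

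\begin{center}
\begin{tabular}{lll}
\hline
Notation&Description&Section\\
\hline
$\Pi_n$, $\sigma$&isolated invariant sets in $\R^n$, stabilization&\ref{sec:spaces}\\
$\cA$, $\cW$, $\cB$&attractors, submanifolds, fields with a block&\ref{sec:att}\\
$\Pi^\bullet_n$, $\cA^\bullet_n$&drained sets and their attractors&\ref{sec:drain}\\
$\cA^0_n$&attractors whose basin contains $0$&\ref{sec:drain}\\
$h$, $\cI$&the Conley index and its target&\ref{sec:index}\\
$\cF_n$, $\cG_n$&marked attractors, attractors marked by the inclusion&\ref{sec:index}, \ref{sec:fiber}\\
$H(P)$, $\cH(P)$&$h$-cobordism space, stable $h$-cobordism space&\ref{sec:fiber}\\
$\Pi_n^{(r)}$&attractor filtrations of length $r$&\ref{sec:morse}\\
\hline
\end{tabular}
\end{center}

\section{Proofs of the auxiliary lemmas}\label{app:proofs}

\begin{proof}[Proof of Lemma \ref{lem:total}]
Let $N$ isolate $S$ for the total flow, and fix $\lambda_0$. Choose a compact neighborhood $N_0$ of $S_{\lambda_0}$ with $\{\lambda_0\}\times N_0\subset\Int N$. For $\lambda$ near $\lambda_0$, compactness gives $S_\lambda\subset\Int N_0$ and $N_0\subset N_\lambda$. Hence $S_\lambda=\Inv_{v_\lambda}(N_0)$, which is continuity at $\lambda_0$.

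Conversely, let $(v,S)$ be a family. Cover $\Lambda$ by finitely many closed sets $\Lambda_i$ such that a fixed $N_i$ isolates $S_\lambda$ for all $\lambda\in\Lambda_i$. Then $S$ is compact. The set
\[
\{(\lambda,x)~|~x\in\Int N_i\text{ whenever }\lambda\in\Lambda_i\}
\]
is open and contains $S$. Any compact neighborhood of $S$ inside it isolates $S$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:form}]
We work with the total flow $\phi$. Put $O=\Lambda\times\{0\}$. This set is asymptotically stable, and we now write $U_0$ for its total basin.

Let $A\supset O$ be a family of attractors, and put $S=A\smallsetminus U_0$. This set is compact and invariant. Take a compact neighborhood of $S$ that lies in the basin of $A$ and misses $O$. A complete orbit in it lies in $A$ and does not converge to $O$, so it lies in $S$. Thus $S$ is isolated. Since $A$ is stable, $\Wu(S)\subset A$, and so $S$ is drained. The $\alpha$-limit set of an orbit in $A\smallsetminus O$ misses $U_0$: otherwise it would meet $O$, and stability would force the orbit to lie in $O$. Hence $A=\Wu(S)\cup O$.

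Now let $S$ be a drained family with isolating neighborhood $N$. The set $N^-$ of points whose backward orbits stay in $N$ is a compact subset of $\Wu(S)$. So $K=N^-\cap\partial N$ is a compact subset of $U_0$. Therefore
\[
A=\Wu(S)\cup O=N^-\cup\phi\bigl([0,\infty)\times K\bigr)\cup O
\]
is compact and invariant, and $A\smallsetminus U_0=S$. To prove asymptotic stability, let $z_l\to z\in A$. We show that, for large $l$, the forward orbit of $z_l$ stays uniformly close to $A$ and converges to $A$.

If $z\in U_0$, this holds because convergence to $O$ is locally uniform in $U_0$. If $z\in S$, let $t_l\le\infty$ be the first time at which the orbit of $z_l$ meets $\partial N$. Then $t_l\to\infty$. Every limit of points $\phi(s_l,z_l)$ with $0\le s_l\le t_l$ lies in $N^-$: it lies in $S$ if the $s_l$ are bounded, and its backward orbit stays in $N$ if $s_l\to\infty$. When $t_l=\infty$, the orbit converges to $S$. When $t_l<\infty$, the exit points accumulate only on $K\subset U_0$, and the first case controls the rest of the orbit.

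Thus $A$ is an attractor of the total flow, and it is a family by Lemma \ref{lem:total}. Compatibility with $\sigma$ follows from $\Wu(S\times\{0\})=\Wu(S)\times\{0\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ambient}]
Let $\Emb_P(V,Z)$ be the space of embeddings of an $h$-cobordism $V$ in $Z$ that are the identity on $P$. Then $H(P;Z)$ is the disjoint union of the bases of the principal bundles
\[
\Emb_P(V,Z)\to\Emb_P(V,Z)/\Diff_P(V),
\]
where $V$ runs through the diffeomorphism classes relative to $P$. The same holds for $Z'$. So it suffices to show that $\Emb_P(V,Z)$ is weakly contractible for every $Z$.

By the $s$-cobordism theorem and the realization of Whitehead torsions, $h$-cobordisms of dimension at least $6$ are invertible. Hence there is a chain $V_0\subset V_1\subset V_2\subset V_3$ of cobordisms on $P$ in which $V_0$ is a collar, $V_1=V$, and both $V_2\smallsetminus\Int V_0$ and $V_3\smallsetminus\Int V_1$ are product cobordisms. Put $E_i=\Emb_P(V_i,Z)$ and consider the restriction maps
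\[
E_3\to E_2\to E_1\to E_0 .
\]
The composites $E_3\to E_1$ and $E_2\to E_0$ are weak equivalences, since attaching an exterior collar does not change the homotopy type of an embedding space. By the two-out-of-six property, $E_1\to E_0$ is a weak equivalence. Finally, the space $E_0$ of collars of $P$ in $Z$ is contractible.
\end{proof}

\end{document}
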